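\documentclass{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsthm,amssymb,mathtools}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{conjecture}[maintheorem]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
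\newcommand{\cP}{\mathcal{P}}
\newcommand{\uA}{\underline{A}}
\newcommand{\ufa}{\underline{\mathfrak{a}}}
\newcommand{\TCm}[1]{\mathrm{TC}^{-}_{(#1)}}
\newcommand{\TF}[1]{\mathrm{TF}_{(#1)}}
\newcommand{\Kalg}{\mathrm{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nm}{nm}
\newcommand{\MU}{\mathrm{MU}}

\begin{document}

\title{Redshift for Higher Topological Hochschild Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tensoring a commutative ring spectrum with the $d$-torus produces its $d$-fold topological Hochschild homology. For every $d$ and every prime $p$, we show that the homotopy fixed points of the torus action have chromatic height exactly $d-1$ for $\F_p$ and exactly $d$ for $\Z$. The proof starts from the Tambara ideal that presents the norm of $\F_p$ as a quotient of the Burnside functor.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
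\tableofcontents

\section{Introduction}

Chromatic homotopy theory sorts commutative ring spectra by their height. At a fixed prime $p$, the \emph{height} of $R$ is the supremum of those $n\geq 0$ for which $K(n)\wedge R\neq 0$, or $-1$ if there are none. Thus $\F_p$, $\Z$ and $ku$ have heights $-1$, $0$ and $1$. The redshift philosophy of Ausoni and Rognes \cite{AR} predicts that algebraic $K$-theory raises height by one. For commutative ring spectra of nonnegative height this is now a theorem \cite{CMNN,Y,BSY}. In particular, the $d$-fold iterate $\Kalg^{(d)}(\F_p)$ has height $d-1$.

Beyond its height, little is known about iterated $K$-theory. The standard approach to a single application of $\Kalg$ is the trace to topological Hochschild homology. Iterating the trace gives a ring map
\[
	\Kalg^{(d)}(R)\longrightarrow \TCm{d}(R)\coloneqq(\Lambda_\T R)^{h\T},
\]
where $\T$ is the $d$-torus and $\Lambda_\T R=\T\otimes R$ is the $d$-fold topological Hochschild homology of $R$.

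The fixed points of $\Lambda_\T R$ were studied by Brun--Carlsson--Dundas \cite{BCD} and Carlsson--Douglas--Dundas \cite{CDD}, who proposed them as a computable substitute for iterated $K$-theory in the study of chromatic phenomena. The expectation behind this proposal is that a torus of rank $d$ raises height by $d$, and the basic test case is whether $\TCm{d}(\F_p)$ has height $d-1$. A ring map can only lower height, so redshift for $K$-theory supplies the upper bound and leaves the lower bound open.

For $d=1$ the answer is classical. For larger $d$, the strongest published result that we know of is due to Veen \cite{V}. For $p\geq 5$ and $d\leq p$, he computes $\pi_*\Lambda_\T\F_p$ and deduces that $v_{d-1}$ is nonzero in the connective Morava $K$-theory $k(d-1)_*\TCm{d}(\F_p)$. Work of Ausoni and Dundas on extending this range has also been reported. To determine the height, one needs \emph{every} power of $v_{d-1}$ to be nonzero. We prove this with no restriction on $d$ or $p$.

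\begin{maintheorem}[Theorem~\ref{thm:height}]
\label{main:height}
For every prime $p$ and every $d\geq 1$, the ring spectrum $\TCm{d}(\F_p)$ has height exactly $d-1$, and $\TCm{d}(\Z)$ has height exactly $d$.
\end{maintheorem}

We do not compute $\pi_*\Lambda_\T\F_p$. Instead, we show that the question is insensitive to replacing a discrete ring by a suitable ring spectrum with the same $\pi_0$. Say that a commutative ring spectrum is \emph{additive modulo $p$} if it is complex orientable and the $p$-series of its formal group law vanishes modulo $p$. Every commutative $\Z$-algebra is an example. Let
\[
	\TF{d}(R)\coloneqq\operatorname*{holim}_m\,(\Lambda_\T R)^{\T[p^m]}
\]
be the higher topological Frobenius homology of \cite{CDD}, formed from genuine fixed points.

\begin{maintheorem}[Theorem~\ref{thm:truncation}]
\label{main:truncation}
Let $R$ be a connective commutative ring spectrum that is additive modulo $p$, and let $n\geq1$. Then $\TF{d}(R)\to\TF{d}(\pi_0R)$ is a $K(n)$-equivalence. Moreover, $\TCm{d}(R)$ is $K(n)$-acyclic if and only if $\TCm{d}(\pi_0R)$ is.
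\end{maintheorem}

For the circle, truncation and vanishing theorems of this kind appear in \cite{BCM,Ma,LMMT,KM}, where they are tied to algebraic $K$-theory. For a torus, we use the fact that $\Lambda_\T R$ is built from Hill--Hopkins--Ravenel norms. We handle these by the method of Guillou, Keyes and Mehrle \cite{GKM}: relations in a ring generate a Tambara ideal of relations in its norm, and this ideal can be computed inside the Burnside functor. Our relation is that $v_n$ is a multiple of $p$ in $\MU_*R$. We find that the Tambara ideal generated by $p$ has square zero modulo $p$, whatever the size of the group $G$. The norm of the relation then bounds the $v_n$-torsion in a $G$-fold smash power by $2|G|$. The connectivity of a smash power also grows linearly in $|G|$, and Theorem~\ref{main:truncation} comes from comparing the two rates.

To deduce Theorem~\ref{main:height}, we apply Theorem~\ref{main:truncation} to a generalized Tate construction on connective Lubin--Tate theory. The idea of detecting redshift with the residual action on a Tate construction is due to Yuan \cite{Y}.

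\begin{remark}
Some hypothesis on $R$ is needed in Theorem~\ref{main:truncation}. The ring $\TCm{d}(\bbS)$ maps to $\bbS$, so it has infinite height, while $\TCm{d}(\Z)$ has height $d$.
\end{remark}

For rings of positive height, the expected statement is the following. We do not prove it.

\begin{conjecture}
\label{conj}
If $R$ is a connective commutative ring spectrum of height $h\geq1$, then $\TCm{d}(R)$ has height $h+d$.
\end{conjecture}

Theorem~\ref{main:height} does verify Conjecture~\ref{conj} for one ring at each height, namely $\Kalg^{(h)}(\Z)$ (Corollary~\ref{cor:iterated}).

The ideal computation has a second application, independent of the rest of the paper. It shows that the Witt--Burnside ring of $\Z_p^d$ over a field of characteristic $p$ is reduced (Proposition~\ref{prop:witt}). Miller proved this for $d=2$ and left $d>2$ open \cite{Mi}.

\subsection*{Conventions}

\begin{itemize}
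	\item The letter $G$ always denotes a finite abelian $p$-group, and $e$ is the trivial group. The \emph{rank} of $G$ is its minimal number of generators.
	\item Commutative ring spectra are $E_\infty$, and a ring is identified with its Eilenberg--Mac~Lane spectrum. A spectrum is \emph{$c$-connective} if its homotopy vanishes below degree $c$.
	\item A $G$-spectrum is genuine unless it is called Borel. We write $Z^K$, $\Phi^KZ$ and $Z^{hK}$ for categorical, geometric and homotopy fixed points.
	\item The class $v_n\in\MU_*$ is the coefficient of $x^{p^n}$ in the $p$-series. For $n\geq 1$, we regard $k(n)$ as an associative $\MU$-algebra with homotopy $\F_p[v_n]$ \cite{An}.
\end{itemize}

\section{The Norm of \texorpdfstring{$\F_p$}{F\_p}}

Let $\uA$ be the Burnside $G$-Tambara functor, so that $\uA(G/H)$ is the Burnside ring $A(H)$. The marks $\phi_K(X)=|X^K|$ embed $A(H)$ in $\prod_{K\leq H}\Z$. Since $G$ is abelian, the Weyl actions on $\uA$ are trivial. Restriction leaves marks unchanged, and for $H,K\leq L$ we have
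\begin{equation}
\label{eq:marks}
	\phi_K(\tr_H^Lx)=
	\begin{cases}
		[L:H]\,\phi_K(x) & K\leq H,\\
		0 & K\not\leq H,
	\end{cases}
	\qquad
	\phi_K(\nm_H^Lx)=\phi_{H\cap K}(x)^{[L:HK]}.
\end{equation}

Following \cite[Section~2]{GKM}, we present $\F_p$ as a pushout and apply the left adjoint $n_e^G$ from commutative rings to $G$-Tambara functors:
\[
	\begin{tikzcd}
		\Z[x] \ar[r,"x\mapsto p"] \ar[d,"x\mapsto 0"'] & \Z \ar[d]\\
		\Z \ar[r] & \F_p
	\end{tikzcd}
	\qquad\leadsto\qquad
	\begin{tikzcd}
		\uA[x_{G/e}] \ar[r,"x\mapsto p"] \ar[d,"x\mapsto 0"'] & \uA \ar[d]\\
		\uA \ar[r] & n_e^G\F_p.
	\end{tikzcd}
\]

\begin{definition}
We write $\ufa\subset\uA$ for the Tambara ideal generated by $p\in\uA(G/e)$.
\end{definition}

The second pushout identifies $n_e^G\F_p$ with $\uA/\ufa$. By \cite{Ho,U}, this is also $\underline{\pi}_0$ of the $G$-spectrum $N_e^G\F_p$.

\begin{proposition}
\label{prop:ideal}
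For every $H\leq G$, the marks identify $\ufa(G/H)$ with
\[
	\mathfrak b(H)=\prod_{K\leq H}p\,[H:K]\,\Z.
\]
\end{proposition}

\begin{proof}
If $m$ is a power of $p$, then $pm$ divides $p^m$. For $L\leq H$, consider $b_L=\tr_L^H\nm_e^L(p)\in\ufa(G/H)$. By \eqref{eq:marks}, its mark at $K$ is $[H:L]\,p^{[L:K]}$ if $K\leq L$, and zero otherwise. So $b_L$ lies in $\mathfrak b(H)$. The matrix of marks of the $b_L$ is triangular with diagonal entries $p[H:L]$, so the $b_L$ form a basis of $\mathfrak b(H)$. Hence $\mathfrak b(H)\subset\ufa(G/H)$.

For the other inclusion, it suffices to check that $\mathfrak b$ is a Tambara ideal, because $p\in\mathfrak b(e)$. It is levelwise an ideal, and it is closed under restrictions and transfers by \eqref{eq:marks}. If $x\in\mathfrak b(H)$ and $H,K\leq L$, then $\phi_K(\nm_H^Lx)$ is divisible by $(p[H:H\cap K])^{[L:HK]}$. This is a multiple of $p[L:HK][H:H\cap K]=p[L:K]$.
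\end{proof}

\begin{example}
For $G=C_2$ and $t=[C_2/e]$, the basis is $b_e=2t$ and $b_{C_2}=2+t$, and the quotient at the top level is $\Z/4$. This agrees with the example in \cite[Section~2]{GKM}. Note that $(2+t)^2=2(2+3t)$.
\end{example}

The divisibility in this example holds in general.

\begin{corollary}
\label{cor:square}
We have $\ufa(G/G)^2\subset p\,\ufa(G/G)$. In particular, $\nm_e^G(p^2)$ is divisible by $p$ in $A(G)$.
\end{corollary}

\begin{proof}
The inclusion is clear for $\mathfrak b(G)$, and $\nm_e^G(p^2)=\nm_e^G(p)^2$.
\end{proof}

\subsection{Comparison to Witt--Burnside Rings}

Brun related norms of rings to the Witt--Burnside rings of Dress and Siebeneicher \cite{Br,DS}. In that language, the $b_L$ are Witt vectors with a single nonzero coordinate, and Proposition~\ref{prop:ideal} says that ghost components in characteristic $p$ should be read modulo $p$ times the index. We apply this to $\Gamma=\Z_p^d$.

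The ring $W_\Gamma(R)$ is the set of tuples $(a_H)$ of elements of $R$ indexed by the open subgroups of $\Gamma$. Ring maps act coordinatewise, and for each open $K$ the ghost component
\[
	w_K(a)=\sum_{H\supset K}[\Gamma:H]\,a_H^{[H:K]}
\]
is a ring homomorphism $W_\Gamma(R)\to R$ \cite{DS}. For $d=2$, the last sentence of the next result is due to Miller and Miller--Steinhurst \cite{Mi,MS}.

\begin{proposition}
\label{prop:witt}
Let $k$ be a field of characteristic $p$. Then $W_\Gamma(k)$ embeds in a product of copies of the $p$-typical Witt vectors $W(\bar k)$. In particular, it is reduced and $p$-torsion free.
\end{proposition}

\begin{proof}
Since $W_\Gamma$ preserves injections, we may take $k=\bar k$. If $a\equiv b$ modulo $p$ in $W(k)$, then $a^{p^j}\equiv b^{p^j}$ modulo $p^{j+1}$. So $w_K$, reduced modulo $p[\Gamma:K]$, factors through the surjection $W_\Gamma(W(k))\to W_\Gamma(k)$. Composing with a negative power of Frobenius, we see that
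\[
	\psi_K(a)=\sum_{H\supset K}[\Gamma:H]\,\tau\bigl(a_H^{1/[\Gamma:H]}\bigr)
\]
is a ring homomorphism $W_\Gamma(k)\to W(k)/p[\Gamma:K]$, where $\tau$ is the Teichm\"uller lift. If $K$ is instead closed of infinite index, the same sum over open $H$ converges in $W(k)$. It is congruent to $\psi_{K+p^m\Gamma}$ modulo $p^m$ for every $m$, so it is a ring homomorphism to $W(k)$.

Now let $a\neq0$. Among the subgroups $H$ of least index with $a_H\neq0$, choose one for which the exponent $p^{c}$ of $\Gamma/H$ is largest. Choose a basis $\gamma_1,\dots,\gamma_d$ of $\Gamma$ such that $H$ is spanned by elements $p^{c_i}\gamma_i$ with $c_1=c$, and let $K$ be spanned by those with $i\geq2$. Suppose that $H'\supset K$ has the same index as $H$ and that $a_{H'}\neq0$. Then $H'\supset K+p^c\Gamma=H$, so $H'=H$. Therefore $\psi_K(a)$ is a unit multiple of $[\Gamma:H]$, and is nonzero.
\end{proof}

\section{Norms of Connected Modules}

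In this section we fix $n\geq1$, $d\geq 1$, and a connective commutative ring spectrum $R$ that is additive modulo $p$. The two formal group laws over $\MU_*R$ are isomorphic, so both $p$-series vanish modulo $p$. Hence
\begin{equation}
\label{eq:relation}
	v_n=pa\qquad\text{for some }a\in\MU_*R.
\end{equation}

We use the following standard facts; see \cite{HHR} and \cite[Section~9]{BH} for norms.
\begin{enumerate}
	\item The norm $N_e^G$ is symmetric monoidal and preserves connective objects and geometric realizations. On endomorphisms of the sphere it induces $\nm_e^G\colon\Z\to A(G)$. The restriction of $N_e^GJ$ to $H$ is $N_e^H(J^{\wedge G/H})$, and $\Phi^KN_e^GJ\simeq N_e^{G/K}J$.
	\item If families $\cF'\subset\cF$ differ by a set of pairwise incomparable subgroups $K$, then the cofiber of $(E\cF'_+\wedge Z)^G\to(E\cF_+\wedge Z)^G$ is the wedge of the spectra $(\Phi^KZ)_{hG/K}$.
	\item Products of connective spectra or $G$-spectra commute with geometric realizations. They also commute with smashing with a connective complex having finite skeleta, such as $k(n)$. In both cases, each homotopy group depends only on a finite skeleton.
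\end{enumerate}

We begin by taking the norm of the relation \eqref{eq:relation}.

\begin{lemma}
\label{lem:linear}
For every $R$-module $J$, the class $v_n^{2|G|}$ annihilates $k(n)_*\bigl((J^{\wedge G})_{hG}\bigr)$.
\end{lemma}

\begin{proof}
An element $y\in\MU_{2i}R$ acts on $\MU\wedge J$ by an $\MU$-module map of degree $2i$. Take the $G$-fold smash power of this map over $\MU$, and use the Thom isomorphism for $i$ copies of the complex regular representation. The result is a self-map $P(y)$ of degree $2i|G|$ of the Borel $G$-equivariant $\MU$-module $\MU\wedge J^{\wedge G}$. By \eqref{eq:relation},
\[
	P(v_n^2)=\nm_e^G(p^2)\cdot P(a^2).
\]
This is divisible by $p$, by Corollary~\ref{cor:square}. So after applying $k(n)\wedge_{\MU}(-)_{hG}$, the map $P(v_n^2)$ is zero on homotopy groups.

On the other hand, $v_n^2$ comes from $\MU_*$. Hence $P(v_n^2)$ is multiplication by a class $w\in\MU^*(BG)$ that restricts to $v_n^{2|G|}$ at a point. The cofiber of $v_n^{2|G|}$ on $k(n)$ has homotopy only in degrees less than $2|G||v_n|$, so $w$ maps to zero in the cohomology of $BG$ with coefficients in this cofiber. Therefore
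\[
	w=v_n^{2|G|}w'\quad\text{in }k(n)^*(BG),
\]
where $w'\in k(n)^0(BG)$ restricts to $1$ at a point. Multiplication by $w'$ is a self-map of the Borel $G$-spectrum $k(n)\wedge J^{\wedge G}$ that is an underlying equivalence, so it is an equivalence on homotopy orbits. Since $w$ acts by zero, so does $v_n^{2|G|}$.
\end{proof}

\begin{remark}
If $p=0$ in $\pi_0R$, then $v_n=0$ in $\MU_*R$, and its norm vanishes without any appeal to Corollary~\ref{cor:square}. The corollary is what keeps the bound linear in $|G|$ in mixed characteristic.
\end{remark}

We now pass to genuine fixed points.

\begin{proposition}
\label{prop:vanishing}
For each $q$ there is an $s$ such that $v_n^s$ annihilates $k(n)_q\bigl((N_e^GJ)^G\bigr)$ for all $G$ of rank at most $d$ and all $1$-connective $R$-modules $J$.
\end{proposition}

\begin{proof}
Let $U(c)$ be the same assertion for $c$-connective modules. By (3), it is equivalent to the following: the product $\prod_m(N_e^{G_m}J_m)^{G_m}$ is $K(n)$-acyclic for every sequence of groups $G_m$ of rank at most $d$ and $c$-connective $R$-modules $J_m$. By passing to a subsequence, it is enough to test sequences of constant rank.

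We first prove $U(c)$ for $c\geq2|v_n|+1$. Let $\cF_j$ be the family of subgroups of index at least $p^j$, and put $F_j=((E\cF_j)_+\wedge N_e^GJ)^G$. Then $F_0=(N_e^GJ)^G$, and $F_j=0$ for $p^j>|G|$. By (1) and (2), the cofiber of $F_{j+1}\to F_j$ is
\[
	\bigvee_{[G:K]=p^j}(J^{\wedge G/K})_{hG/K}.
\]
This is $cp^j$-connective, and its $k(n)$-homology is annihilated by $v_n^{2p^j}$, by Lemma~\ref{lem:linear}. Given $q$, choose $j$ with $p^j>q$, and put $s=2(1+p+\dots+p^{j-1})<2p^j$. For $x\in k(n)_qF_0$, the class $v_n^sx$ lifts to $k(n)_*F_j$. Its degree is less than $(1+2|v_n|)p^j\leq cp^j$, while $F_j$ is $cp^j$-connective. So $v_n^sx=0$.

It remains to show that $U(2c)$ implies $U(c)$ for $c\geq 1$. Let the $G_m$ have rank $r$, let the $J_m$ be $c$-connective, and identify each Frattini quotient $G_m/pG_m$ with $D=C_p^r$. Consider the connective $D$-spectrum
\[
	Z=\prod_m(N_e^{G_m}J_m)^{pG_m}.
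\]
We must show that $Z^D$ is $K(n)$-acyclic. We use the cofiber sequence
\[
	(E\cP_+\wedge Z)^D\to Z^D\to\Phi^DZ,
\]
where $\cP$ is the family of proper subgroups of $D$.
\begin{itemize}
	\item If $D'<D$ is a proper subgroup with preimages $G'_m<G_m$, then $Z^{D'}$ is the product of the spectra $\bigl(N_e^{G'_m}(J_m^{\wedge D/D'})\bigr)^{G'_m}$. It is $K(n)$-acyclic by $U(2c)$. The left term is a colimit of such spectra.
	\item Every maximal subgroup of $G_m$ contains $pG_m$, so $\cP$ pulls back to the family of proper subgroups of $G_m$. Since $\widetilde E\cP$ has a model with finite skeleta, (1) and (3) give $\Phi^DZ\simeq\prod_mJ_m$. This is an $R$-module, so it is $K(n)$-acyclic by Lemma~\ref{lem:linear} for the trivial group. \qedhere
\end{itemize}
\end{proof}

\begin{proposition}
\label{prop:equivalence}
Let $G_m$ be groups of rank at most $d$, and let $M_m\to M'_m$ be maps of connective $R$-modules with $1$-connective fibers. Then
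\[
	\prod_m(N_e^{G_m}M_m)^{G_m}\to\prod_m(N_e^{G_m}M'_m)^{G_m}
\]
is a $K(n)$-equivalence.
\end{proposition}

\begin{proof}
Write $\Pi(M)$ for the source, as a functor of the sequence $M=(M_m)$. We first show that $\Pi(M)\to\Pi(M\vee J)$ is a $K(n)$-equivalence for any sequence $J$ of $1$-connective $R$-modules. Dropping the index $m$, the distributive law for norms gives
\[
	\bigl(N_e^G(M\vee J)\bigr)^G\simeq\bigvee_{S}\Bigl(N_e^{K}\bigl(J^{\wedge S/K}\wedge M^{\wedge(G\smallsetminus S)/K}\bigr)\Bigr)^{K}.
\]
Here $S$ runs over the subsets of $G$ up to translation, and $K$ is the stabilizer of $S$. The summand for $S=\varnothing$ is $(N_e^GM)^G$. Proposition~\ref{prop:vanishing} applies to every other summand, with a bound independent of $S$ and $m$. So the cofiber of $\Pi(M)\to\Pi(M\vee J)$ is $K(n)$-acyclic by (3).

Now let $J$ be the fiber of $M\to M'$, and let $C_\bullet$ be the \v{C}ech nerve of this map. Then $|C_\bullet|\simeq M'$, and the diagonal $M\to C_q$ is equivalent to the inclusion $M\to M\vee J^{\vee q}$. Hence $\Pi(M)\to\Pi(C_q)$ is a $K(n)$-equivalence for every $q$. By (1) and (3), $|\Pi(C_\bullet)|\simeq\Pi(M')$.
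\end{proof}

\section{Fixed Points of Tori}

The ring $\Lambda_\T R$ is the free commutative ring spectrum with $\T$-action on $R$. We recall its genuine structure.

\begin{proposition}[\cite{BCD,BDS}]
\label{prop:loday}
Let $R$ be a connective commutative ring spectrum. For each $G\subset\T$, the spectrum $\Lambda_\T R$ underlies a commutative ring $G$-spectrum, naturally in $R$ and compatibly with restriction, with the following properties.
\begin{enumerate}
	\item[(a)] If $Y_\bullet$ is a degreewise finite free simplicial $G$-set with realization $\T$, then $\Lambda_\T R$ is naturally the realization of a simplicial $G$-spectrum with $q$-simplices $N_e^G(R^{\wedge Y_q/G})$.
	\item[(b)] For $K\leq G$, there is an equivalence $\Phi^K\Lambda_\T R\simeq\Lambda_{\T/K}R$ of $G/K$-spectra.
\end{enumerate}
\end{proposition}

\begin{proposition}
\label{prop:TF}
If $R$ is connective and additive modulo $p$, then $\TF{d}(R)\to\TF{d}(\pi_0R)$ is a $K(n)$-equivalence for all $n\geq1$.
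\end{proposition}

\begin{proof}
Put $G_m=\T[p^m]$. A sequential homotopy limit is naturally the fiber of a self-map of the product, so it suffices to treat
\[
	\prod_m(\Lambda_\T R)^{G_m}\to\prod_m(\Lambda_\T\pi_0R)^{G_m}.
\]
Choose a model $Y_\bullet$ for each $G_m$, for instance an edgewise subdivision of the standard simplicial torus. The product commutes with realization, so we may work in a fixed simplicial degree. For $j\geq1$, the map $R^{\wedge j}\to(\pi_0R)^{\wedge j}$ is a map of connective $R$-modules with $1$-connective fiber. Now apply Proposition~\ref{prop:equivalence}.
\end{proof}

To compare genuine and homotopy fixed points, we need an estimate that depends only on the rank of $G$. Fix $n\geq1$, a finite spectrum $V$ of type $n$, and a $v_n$-self map $v$ of $V$. Write $T(n)=v^{-1}V$. By the nilpotence theorem, a ring spectrum is $T(n)$-acyclic if and only if it is $K(n)$-acyclic \cite[Lemma~2.3]{LMMT}.

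\begin{definition}
An object $M$ of a stable $\infty$-category has \emph{exponent at most $s$} if the map $v^s\wedge M\colon\Sigma^{s|v|}V\wedge M\to V\wedge M$ is null in that category.
\end{definition}

Exact functors and products preserve this condition. If two terms of a fiber sequence have exponents at most $s$ and $s'$, then the third has exponent at most $s+s'$.

The next lemma is a variant of the Nikolaus--Scholze formula for cyclic groups \cite[Corollary~II.4.7]{NS}. Its input is their Tate orbit lemma, in the following form \cite[Lemma~II.4.1]{NS}: for a bounded below Borel $C_{p^j}$-spectrum $M$, the canonical map $M^{tC_{p^j}}\to(M^{tC_p})^{hC_{p^{j-1}}}$ is an equivalence.

For $L\leq G$, let $\cC$ be the set of $K\leq L$ with $L/K$ cyclic. For $K\in\cC$ with $K\neq L$, let $K^+/K$ be the subgroup of order $p$ in $L/K$.

\begin{lemma}
\label{lem:tree}
Let $W$ be a connective $G$-spectrum. Suppose that the underlying spectrum of $\Phi^KW$ vanishes for every $K\leq L$ outside $\cC$. Then there is a fiber sequence of Borel $G/L$-spectra
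\[
	W^L\to\prod_{K\in\cC}(\Phi^KW)^{hL/K}\to\prod_{K\in\cC,\ K\neq L}\bigl((\Phi^KW)^{tK^+/K}\bigr)^{hL/K^+}.
\]
\end{lemma}

\begin{proof}
The first map has components $r_K\colon W^L\to(\Phi^KW)^{L/K}\to(\Phi^KW)^{hL/K}$. For $K\neq L$, apply $(-)^{hL/K^+}$ to the Tate square of $\Phi^KW$ for the subgroup $K^+/K$. This gives maps from $(\Phi^KW)^{hL/K}$ and from $(\Phi^{K^+}W)^{hL/K^+}$ to the $K$-th factor on the right, together with a homotopy between their composites with $r_K$ and $r_{K^+}$. Taking differences defines the second map and a nullhomotopy of the composite. The construction is natural and exact in $W$.

We may check that this is a fiber sequence on underlying spectra, so assume $G=L$. By isotropy separation, $W$ has a finite filtration whose quotients are connective and have geometric fixed points concentrated at a single $K\in\cC$. So we may assume that $W$ is of this form. If $K=L$, the claim is that $W^L\simeq\Phi^LW$, which is clear. Otherwise, with $M=\Phi^KW$, the sequence is
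\[
	M_{hL/K}\to M^{hL/K}\to(M^{tK^+/K})^{hL/K^+},
\]
which is a fiber sequence by the Tate orbit lemma.
\end{proof}

\begin{lemma}
\label{lem:rank}
Let $G$ have rank at most $d$, and let $Z$ be a connective $G$-spectrum. Suppose that each $\Phi^KZ$ has exponent at most $s$ as a Borel $G/K$-spectrum. Then $Z^G$ has exponent at most $2^ds$.
\end{lemma}

\begin{proof}
We prove the following by induction on $r$: if $H\leq L\leq G$ and $H$ is generated by $r$ elements, then $\Phi^{L/H}(Z^H)$ has exponent at most $2^rs$ as a Borel $G/L$-spectrum. The case $r=0$ is the hypothesis, and the case $H=L=G$ is the conclusion.

Choose $H'\leq H$ generated by $r-1$ elements, with $H/H'$ cyclic. Let $\cF$ be the family of subgroups $K/H'$ of $G/H'$ such that $KH$ does not contain $L$, and put $W=\widetilde E\cF\wedge Z^{H'}$. The family $\cF$ is pulled back from the family of subgroups of $G/H$ that do not contain $L/H$, so
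\[
	\Phi^{L/H}(Z^H)\simeq W^{L/H'}.
\]
For $H'\leq K\leq L$, the Borel $G/K$-spectrum $\Phi^{K/H'}W$ vanishes unless $KH=L$. If $KH=L$, then $L/K$ is cyclic, and this Borel spectrum is $\Phi^{K/H'}(Z^{H'})$, which has exponent at most $2^{r-1}s$ by induction.

So Lemma~\ref{lem:tree} applies to $W$ and $L/H'$. Each factor in the two products is obtained from some $\Phi^{K/H'}W$ by an exact functor on Borel spectra. Both products therefore have exponent at most $2^{r-1}s$, and the fiber has exponent at most $2^rs$.
\end{proof}

\begin{proposition}
\label{prop:borel}
Let $R$ be any connective commutative ring spectrum and let $n\geq1$. Then $\TF{d}(R)$ is $K(n)$-acyclic if and only if $\TCm{d}(R)$ is.
\end{proposition}

\begin{proof}
Write $X=\Lambda_\T R$ and $G_m=\T[p^m]$. There are ring maps
\begin{equation}
\label{eq:zigzag}
	\TF{d}(R)\to\operatorname*{holim}_mX^{hG_m}\leftarrow X^{h\T}.
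\end{equation}
The second is a $p$-adic equivalence, because the homotopy colimit of the $\T$-spaces $\T/G_m$ has the mod $p$ homology of a point. So if $\TF{d}(R)$ is $K(n)$-acyclic, then so is $X^{h\T}$.

Conversely, suppose that $S=X^{h\T}$ is $K(n)$-acyclic, and hence $T(n)$-acyclic. Since $V$ is finite, $S$ has exponent at most $s$ as an $S$-module, for some $s$. The Borel $\T$-spectrum $X$ is a module over $S$ with trivial action, so it too has exponent at most $s$. For $K\leq G_m$, the group $\T/K$ is again a $d$-torus. By Proposition~\ref{prop:loday}(b), the Borel $G_m/K$-spectrum $\Phi^KX$ therefore has exponent at most $s$. By Lemma~\ref{lem:rank}, every $X^{G_m}$ has exponent at most $2^ds$. So $\TF{d}(R)$ has exponent at most $2^{d+1}s$, and it is $K(n)$-acyclic.
\end{proof}

Propositions~\ref{prop:TF} and~\ref{prop:borel} together give the following.

\begin{theorem}
\label{thm:truncation}
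Let $R$ be a connective commutative ring spectrum that is additive modulo $p$, and let $n\geq1$. Then $\TF{d}(R)\to\TF{d}(\pi_0R)$ is a $K(n)$-equivalence, and $\TCm{d}(R)$ is $K(n)$-acyclic if and only if $\TCm{d}(\pi_0R)$ is. \qed
\end{theorem}

\section{Chromatic Height}

We now construct the ring to which Theorem~\ref{thm:truncation} will be applied. Fix $n\geq1$ and a perfect field $k$ of characteristic $p$. Let $\cE$ be the connective cover of the Lubin--Tate spectrum of a height $n$ formal group over $k$, so that
\[
	\pi_*\cE=W(k)[[u_1,\dots,u_{n-1}]][u],\qquad|u|=2.
\]
Write $\mathfrak m=(p,u_1,\dots,u_{n-1})$, and choose a complex orientation $x$ of $\cE$. Weierstrass preparation in the degree zero coordinate $ux$ gives
\begin{equation}
\label{eq:weierstrass}
	[p](x)=g(x)\,\epsilon(ux),\qquad g(x)=\sum_{i=1}^{p^n}c_iu^{i-1}x^i.
\end{equation}
Here $\epsilon$ is an invertible power series over $\pi_0\cE$, $c_{p^n}=1$, the other $c_i$ lie in $\mathfrak m$, and $c_1$ is a unit multiple of $p$.

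Let $\widetilde\T$ be a second copy of $\T$, and let $D\cong C_p^d$ be the kernel of the $p$-th power map $\widetilde\T\to\T$. The ring spectrum $F(BD_+,\cE)$ has a residual $\T$-action, with homotopy fixed points
\[
	O=F(B\widetilde\T_+,\cE),\qquad\pi_*O=\pi_*\cE[[x_1,\dots,x_d]],
\]
where the power series are taken in the graded sense. Extend each nontrivial character of $D$ to $\widetilde\T$, using exponents between $0$ and $p-1$, and let $\Delta\in\pi_*O$ be the product of the Euler classes of these extensions. Each $x_i$ divides $\Delta$.

\begin{definition}
Let $B=F(BD_+,\cE)[\Delta^{-1}]$, a commutative $O$-algebra with $\T$-action.
\end{definition}

The corresponding localization of periodic Lubin--Tate theory is studied in \cite{BHNNNS}. The next lemma is a connective version of the usual argument with level structures.

\begin{lemma}
\label{lem:additive}
If $d\geq n$, then $\tau_{\geq0}B$ is additive modulo $p$. If $d>n$, then moreover $p=0$ in $\pi_0B$.
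\end{lemma}

\begin{proof}
For each character $\chi$ of $D$, the Euler class $x_\chi\in\cE^2(BD)$ satisfies $[p](x_\chi)=0$, so $g(x_\chi)=0$. The difference $x_\chi-x_{\chi'}$ is a unit multiple of $x_{\chi/\chi'}$. Thus $g$ has $p^d$ roots in $\pi_*B$ whose pairwise differences are units. By the Vandermonde determinant, a polynomial of degree less than $p^d$ with these roots is zero.

If $d>n$, it follows that $g=0$ over $\pi_*B$. In particular $c_1=0$, so $p=0$. If $d=n$, it follows that $g(x)=u^{p^n-1}\prod_\chi(x-x_\chi)$. Comparing linear terms gives $c_1=\pm u^{p^n-1}\Delta$, so $p$ divides $u^{p^n-1}$ and hence divides $g$.

In both cases, \eqref{eq:weierstrass} shows that the coefficients of $[p](x)$ are divisible by $p$ in $\pi_*B$. They have nonnegative degree, so the same holds in the $\cE$-algebra $\tau_{\geq0}B$.
\end{proof}

\begin{lemma}
\label{lem:witness}
The ring spectrum $B^{h\T}$ is not $K(n)$-acyclic.
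\end{lemma}

\begin{proof}
Let $\kappa$ be the $\cE$-module $\cE/\mathfrak m$, with homotopy $k[u]$. We will show that no power of $u$ annihilates the unit class in $\pi_*(\kappa\wedge_\cE B^{h\T})$. Then $\kappa[u^{-1}]\wedge_\cE B^{h\T}$ is nonzero, and by the bar construction so is $\kappa[u^{-1}]\wedge B^{h\T}$. This suffices, because $\kappa[u^{-1}]$ is a wedge of suspensions of $K(n)$.

Let $\lambda_1,\dots,\lambda_d$ be the standard characters of $\T$. The pullback of $\lambda_i$ to $\widetilde\T$ has Euler class $t_i=[p](x_i)$. Given positive integers $a_1,\dots,a_d$, put
\[
	Y_i=S(a_1\lambda_1)\times\dots\times S(a_i\lambda_i),\qquad
	M_i=\kappa\wedge_\cE F\bigl(((Y_i)_{h\widetilde\T})_+,\cE\bigr)[\Delta^{-1}],
\]
with $Y_0$ a point. By the Gysin sequence, $M_i$ is the cofiber of $t_i^{a_i}$ on the $O$-module $M_{i-1}$. The $\T$-complex $Y_d$ is finite and free, so $F((Y_d)_+,-)^{h\T}$ commutes with inverting $\Delta$. Restriction along $Y_d\to *$ therefore gives an $\cE$-module map $\kappa\wedge_\cE B^{h\T}\to M_d$ that preserves the unit class.

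We have
\[
	\pi_*M_0=k[u][[x_1,\dots,x_d]][\Delta^{-1}].
\]
Modulo $\mathfrak m$ and $u$, the element $\Delta$ is a product of nonzero linear forms. So $\pi_*M_0$ is a domain in which $u$ is neither zero nor a unit. By \eqref{eq:weierstrass}, each $t_i$ is a unit multiple of $u^{p^n-1}$ in this ring. Hence $\pi_*M_1=\pi_*M_0/u^{a_1(p^n-1)}$. In this module $u^{a_1-1}\neq0$, and a power of each $t_j$ acts by zero.

The latter property passes to cofibers. So for any $a_1$, we may choose $a_2,\dots,a_d$ successively so that $t_i^{a_i}$ annihilates $\pi_*M_{i-1}$. Then $\pi_*M_1\to\pi_*M_d$ is injective, and $u^{a_1-1}$ does not annihilate the unit class of $M_d$.
\end{proof}

The upper bound is a known consequence of results in algebraic $K$-theory. For a commutative ring spectrum $R$, there are ring maps
\begin{equation}
\label{eq:trace}
	\Kalg(R)\to\TCm{1}(R),\qquad\TCm{d}\bigl(\TCm{j}(R)\bigr)\to\TCm{d+j}(R).
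\end{equation}
The first is the trace \cite{BGT}. For the second, apply $\Lambda_\T$ to the equivariant map $\TCm{j}(R)\to\Lambda_{(S^1)^j}R$ and take homotopy fixed points.

\begin{lemma}
\label{lem:upper}
If a commutative ring spectrum $R$ is $K(n)$-acyclic for some $n\geq1$, then $\TCm{d}(R)$ is $K(n+d)$-acyclic. If $R$ is a discrete commutative ring in which $p$ is nilpotent, then $\TCm{d}(R)$ is $K(d)$-acyclic.
\end{lemma}

\begin{proof}
By \eqref{eq:trace}, $\TCm{d}(R)$ is an algebra over $\Kalg^{(d)}(R)$. For $n\geq 1$, the $K$-theory of a $K(n)$-acyclic commutative ring spectrum is $K(n+1)$-acyclic \cite[Theorem~A]{CMNN}. The $K$-theory of a ring in which $p$ is nilpotent is $K(1)$-acyclic \cite{BCM}. Both claims follow by induction on $d$.
\end{proof}

\begin{theorem}
\label{thm:height}
Let $R$ be a nonzero discrete commutative ring and let $d\geq1$.
\begin{enumerate}
	\item[(a)] If $p$ is nilpotent in $R$, then $\TCm{d}(R)$ and $\TF{d}(R)$ have height $d-1$.
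	\item[(b)] If $R$ admits a ring map to $W(k)$ for some perfect field $k$ of characteristic $p$, then $\TCm{d}(R)$ and $\TF{d}(R)$ have height $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
A discrete ring is $K(n)$-acyclic for all $n\geq1$, so the upper bounds follow from Lemma~\ref{lem:upper} and Proposition~\ref{prop:borel}.

In case (a), choose a map from $R$ to a perfect field $k$, which has characteristic $p$. If $d=1$, the lower bound follows from $\pi_0\TCm{1}(k)\cong W(k)$ \cite[Section~6]{BMS} and from \eqref{eq:zigzag}, whose second map is an equivalence for $k$ because $\Lambda_\T k$ is $p$-complete.

In the remaining cases, put $n=d-1$ in (a) and $n=d$ in (b), so that $n\geq1$. Form $B$ for this $n$ and $k$, and let $R'=\tau_{\geq0}B$. By the universal property of $\Lambda_\T$, the map $R'\to B$ extends to a $\T$-equivariant ring map $\Lambda_\T R'\to B$. This gives a ring map $\TCm{d}(R')\to B^{h\T}$, so $\TCm{d}(R')$ is not $K(n)$-acyclic, by Lemma~\ref{lem:witness}. By Lemma~\ref{lem:additive} and Theorem~\ref{thm:truncation}, neither is $\TCm{d}(\pi_0B)$.

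The ring $\pi_0B$ is a $W(k)$-algebra, and in case (a) it is a $k$-algebra by Lemma~\ref{lem:additive}. In either case it receives a ring map from $R$. Hence $\TCm{d}(R)$ is not $K(n)$-acyclic, and by Proposition~\ref{prop:borel}, neither is $\TF{d}(R)$.
\end{proof}

\begin{remark}
In the terms of \cite{V}, part (a) says that the unit map
\[
	\F_p[v_{d-1}]\to k(d-1)_*\bigl((\Lambda_\T\F_p)^{h\T}\bigr)
\]
is injective for all $p$ and all $d\geq2$. The same then holds for any spectrum with a unital map to $\TCm{d}(\F_p)$, such as the higher topological cyclic homology of $\F_p$ defined in \cite{CDD}.
\end{remark}

\begin{corollary}
\label{cor:iterated}
For $h\geq1$, the ring spectrum $\TCm{d}\bigl(\Kalg^{(h)}(\Z)\bigr)$ has height $h+d$.
\end{corollary}

\begin{proof}
By \eqref{eq:trace}, there are ring maps
\[
	\Kalg^{(h+d)}(\Z)\to\TCm{d}\bigl(\Kalg^{(h)}(\Z)\bigr)\to\TCm{h+d}(\Z).
\]
The source has height at most $h+d$ by \cite[Theorem~A]{CMNN}, and the target has height $h+d$ by Theorem~\ref{thm:height}.
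\end{proof}

\end{document}
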